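\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{invariant}[theorem]{Invariant}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\len}{\operatorname{len}}

\title{Parallel Dynamic Maximal Matching with\\ Constant Work and Sublogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized parallel algorithm that maintains a maximal matching under batches of edge insertions and deletions. It uses $O(1)$ expected amortized work per update. With high probability, it processes a batch of $k$ updates in depth
$O(\log k/\log\log k+\log\log N)$
on a CRCW PRAM. Here $N$ bounds the number of vertices plus the number of updates, and the adversary is oblivious. Depth $\Omega(\log k/\log\log k)$ is necessary even with polynomial work. Thus the work is optimal, and for every batch size the depth is optimal up to the additive term. The earlier depth bounds were $O(\log^4 N)$ with polylogarithmic work [Ghaffari and Trygub, SPAA'24] and $O(\log^3 N)$ with constant work [Blelloch and Brady, SPAA'25]. Our bounds hold for hypergraphs of every fixed rank. For arbitrary rank $r$, we obtain $O(r^3)$ work per update and depth $O(\log N/\log\log N)$.
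\end{abstract}

\section{Introduction and related work}

A dynamic algorithm keeps a solution up to date while its input changes. A parallel dynamic algorithm must do so for many changes at once. Its total work should be proportional to the number of changes, and each batch of changes should have small depth. For maximal matching, optimal work is known to be attainable. In this paper we determine how small the depth can be at the same time, up to an additive doubly logarithmic term.

\paragraph{Parallel computation.}
The \emph{work} of a computation is its number of operations, and its \emph{depth} is its number of parallel steps. Sublogarithmic depth bounds depend on the model. We use the CRCW PRAM in which an arbitrary one of several concurrent writes succeeds. Our upper bounds therefore also hold in the model of~\cite{BB25}, which has concurrent writes and unbounded forking.

\paragraph{Sequential dynamic algorithms.}
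Onak and Rubinfeld~\cite{OR10} maintained a constant-factor approximate matching in polylogarithmic amortized time. Baswana, Gupta, and Sen~\cite{BGS11} maintained a maximal matching in $O(\log n)$ amortized time on $n$ vertices, and Solomon~\cite{Sol16} reduced this to $O(1)$. For hypergraphs of rank $r$, Assadi and Solomon~\cite{AS21} gave the bounds $O(r^3)$ and $O(r^2)$; the proof of the second is questioned in~\cite{BB25}. All of these algorithms are randomized and assume an oblivious adversary, as we do.

\paragraph{Parallel dynamic algorithms.}
Ghaffari and Trygub~\cite{GT24} gave the first parallel algorithm with polylogarithmic bounds. It has $O(r^8\log^9N)$ amortized work per update and $O(\log^4N)$ depth per batch, both with high probability. Blelloch and Brady~\cite{BB25} obtained $O(r^3)$ expected amortized work and $O(\log^3m)$ depth, where $m$ is the largest number of edges present. This is the work closest to ours. For graphs of arboricity $c$, Blelloch et al.~\cite{BBD26} obtained depth $O(\log^2n)$ with $O(c+\log n)$ work per update.

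\paragraph{Our result.}
We keep the work bound of~\cite{BB25} and make the depth sublogarithmic. For fixed rank, the depth is governed by the size of the batch instead of the size of the graph.

\begin{theorem}[Informal; see Theorems~\ref{thm:main} and~\ref{thm:lower}]
In graphs, and in hypergraphs of any fixed rank, a maximal matching can be maintained with $O(1)$ expected amortized work per update and depth
\[
O\Big(\frac{\log k}{\log\log k}+\log\log N\Big)
\]
for a batch of $k$ updates. The first term is necessary. For arbitrary rank $r$, it can be maintained with $O(r^3)$ expected amortized work per update and depth $O(\log N/\log\log N)$ per batch.
\end{theorem}

The first bound is tight whenever $k\ge(\log N)^{\log\log\log N}$, and the second is tight as a function of $N$. The depth bounds hold with high probability for each batch and are not amortized. The work bounds hold in expectation, as in~\cite{BB25}.

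Our main contribution is a reduction from the dynamic problem to the static one. A batch needs only a constant number of grouping operations and \emph{one} static maximal matching computation. For fixed rank, that computation has only $k^{O(1)}$ edges. The published static algorithms known to us have at least logarithmic depth (see, e.g., \cite{Luby86,II86,BB25,RSSW26}), so we also include a proof of the sublogarithmic static bound that we need.

\section{Preliminaries}

\paragraph{Hypergraphs and matchings.}
We refer to hyperedges as edges. By adding private dummy vertices, we assume that every edge has exactly $r\ge2$ vertices. Two edges \emph{meet} if they share a vertex. An edge is \emph{free} if it meets no edge of the current matching $\M$. So $\M$ is maximal exactly when no edge is free.

\paragraph{Update model.}
The hypergraph starts empty and receives $t$ updates in nonempty batches. The whole sequence is fixed in advance, but is revealed one batch at a time. Edges carry identifiers, and a reinserted edge counts as a new edge. We are given an upper bound $N$ on the number of vertices plus $rt$. ``With high probability'' means with probability $1-N^{-c}$ for an arbitrarily large constant $c$. Logarithms are binary, and $\log k/\log\log k$ is read as $1$ for $k<4$.

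\paragraph{The machine.}
In each step processors $1,\dots,p$ are active, for some previously computed $p$, and the work is the sum of these numbers. Words have $O(\log N)$ bits. The memory has polynomial size and is initially zero; we do not optimize space. A processor can draw a uniform random integer in one step. We generate random orders by $O(\log N)$-bit priorities and ignore the polynomially small probability of a tie.

\paragraph{Parallel primitives.}
We use three known results on arrays of length $s$. Each takes $O(s)$ work.
\begin{itemize}
\item Prefix minima can be computed in depth $O(\log\log s)$~\cite{BSV93}.
\item Given integers $a_i\ge0$, one can compute integers $b_0=0,b_1,\dots,b_s$ with $b_i-b_{i-1}\ge a_i$ and $b_i\le2(a_1+\dots+a_i)$, deterministically in depth $O(\log\log s)$~\cite{GZ95}. We use these approximate prefix sums to allocate processors and memory, and to compact arrays.
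\item Items with keys in $\{1,\dots,s\}$ can be placed in $O(s)$ cells so that equal keys are separated only by empty cells. This takes depth $O(\log^*s)$ and fails with probability $O(1/s)$~\cite{BH95}.
\end{itemize}

\begin{lemma}[Grouping]\label{lem:group}
Any $s$ items with $O(\log N)$-bit keys can be grouped by key with $O(s)$ expected work and, with high probability, $O(\log\log N)$ depth. Each group $Z$ gets its own array segment, and its $i$-th item lies among the first $2i$ cells. In particular, the length $\|Z\|$ of the segment satisfies $|Z|\le\|Z\|\le2|Z|$.
\end{lemma}
\begin{proof}
By a concurrent write, replace each key by the index of one item that has it. Apply the third primitive. If it fails, sort by comparing all pairs when $s\le\log N$. Otherwise run $O(\log N)$ copies at a time until one succeeds. Either fallback adds $O(s)$ expected work. Find the ends of the segments by prefix minima, and compact each segment by approximate prefix sums. Segments shorter than $\log\log s$ are compacted sequentially, with one processor for every $\log\log s$ cells.
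\end{proof}

\begin{lemma}[Bags]\label{lem:bag}
A family of sets can be maintained under batches of insertions and deletions, with $O(1)$ expected amortized work per entry and, with high probability, $O(\log\log N)$ depth per batch. Each set $B$ is stored in an array whose used length satisfies $|B|\le\len(B)\le4|B|$.
\end{lemma}
\begin{proof}
Each item stores the positions of its entries. Group the insertions by set and append the segments, doubling capacities when needed. Group the deletions by set and erase their cells. For a group $Z$ of deletions, add $\|Z\|$ to a counter of the set. When the counter exceeds $\len(B)/4$, compact the array and reset the counter; the deletions pay for this. At least half of the used cells have held an entry since the last compaction, so at least a quarter still do.
\end{proof}

\paragraph{Static matching.}
Section~\ref{sec:static} proves the following.

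\begin{theorem}\label{thm:static}
Given a rank-$r$ hypergraph with $m$ edges and any $N\ge rm$, a maximal matching can be computed in depth $O(\log N/\log\log N)$ with high probability in $N$. The expected work is $O(rm+r^3\nu)$, where $\nu$ is the expected size of the output.
\end{theorem}

\section{Algorithm}

\subsection{Overview}

The standard way to protect a matched edge from an oblivious adversary is to draw it at random from a large star~\cite{BGS11,Sol16,AS21}. The adversary then deletes about half of the star before it hits that edge, and these deletions pay for the repair. We call such a draw \emph{settling} the star. As in~\cite{GT24}, we set the rest of the star aside so that no deletion pays twice. As in~\cite{BB25}, levels differ by factors of two, and evictions are paid for in aggregate.

Settling evicts the matched edges that meet the new edge. This frees other vertices, whose stars are then settled in turn. The earlier parallel algorithms follow this cascade to its end within the batch, which takes logarithmically many rounds.

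Our starting point is that the cascade is needed only for the amortization. Maximality can be restored by one static computation that evicts nothing. We therefore perform just one round of settling per batch. Some large stars are then scanned without being settled. Such a scan has to be paid for by settling a comparable number of edges, but they need not be the same edges.

One option is to settle, in the next batch, all large stars that were scanned in this one. This gives our bound for arbitrary rank. However, a small batch may then inherit the backlog of a large one. To make the depth depend on $k$, we instead settle only about $k$ of the \emph{heaviest stars in the whole hypergraph}. For fixed rank, only $O(k)$ matched edges then change, so only $O(k)$ vertices are scanned. The stars that we did not select are at most about as heavy as those that we did, so the selected stars pay for all the scans. Moreover, the edges that become free have a vertex cover of size $O(k)$. This lets us shrink the static problem to $k^{O(1)}$ edges.

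\subsection{General structure: levels, temporary deletions, and buckets}

Every matched edge $e$ has an integer \emph{level} $\ell(e)\ge0$, a \emph{weight} $w(e)=2^{\ell(e)}$, and a set $\D(e)$ of \emph{temporarily deleted} edges. Its level does not change while it stays in $\M$. An edge that is neither matched nor temporarily deleted is \emph{active}, and it also has a level. Between batches we maintain the following.

\begin{invariant}\label{inv}
The set $\M$ is a matching. Each temporarily deleted edge belongs to exactly one set $\D(e)$, and it meets $e$. Each active edge $f$ meets a matched edge, and $\ell(f)$ is the largest level of a matched edge that it meets.
\end{invariant}

In particular, $\M$ is maximal. Each vertex stores the matched edge that covers it, if any. The \emph{bucket} $B(v,j)$ is the set of active edges of level $j$ that contain $v$, stored as in Lemma~\ref{lem:bag}. An edge enters or leaves its $r$ buckets whenever it becomes or ceases to be active. The set $\D(e)$ is an array in which edges deleted by the adversary are merely flagged.

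A \emph{star} is a set of active edges with a common vertex. A star $S$ is \emph{large} if
\[
|S|\ge256\,r\,2^{\ell(f)}\qquad\text{for every }f\in S.
\]

\subsection{The update algorithm}

\begin{framed}
\noindent\textbf{Procedure \texttt{process-batch}.}
\begin{enumerate}
\item Select a family of pairwise edge-disjoint large stars, by Rule A or Rule B below. Let $P$ be their union.
\item Run \texttt{settle} on these stars. This adds some edges to $\M$ and evicts others.
\item Carry out the adversary's deletions. Let $X$ be the set of edges that entered or left $\M$ in Steps 2 and 3.
\item Call an active edge \emph{touched} if it lies in $B(v,j)$ for some $e\in X$, $v\in e$, and $j\le\ell(e)$. Let $U$ consist of the touched edges, the inserted edges, the evicted edges, and the sets $\D(e)$ of all edges $e$ that left $\M$. Omit deleted edges from $U$, and take the touched edges out of their buckets.
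\item Compute a maximal matching of the set $F$ of free edges in $U$. Add its edges $e$ to $\M$, with $\ell(e)=0$ and $\D(e)=\emptyset$.
\item Make all other edges of $U$ active, with the levels prescribed by Invariant~\ref{inv}.
\end{enumerate}
\end{framed}

This preserves the invariant. Indeed, an active edge $f$ that is not touched meets no edge of $X$ of level at least $\ell(f)$. So it still meets a matched edge of level $\ell(f)$, and none of higher level. The edges of $U$ are handled in Steps 5 and 6.

\subsubsection{One round of settling}

If every star simply drew an edge, the drawn edges could all collide at a few vertices of high degree. We first regroup the edges around such vertices.

\begin{framed}
\noindent\textbf{Procedure \texttt{settle}.}
\begin{enumerate}
\item Let $P_u$ be the set of edges of $P$ that contain $u$, and let $\Delta(f)=\max_{u\in f}\|P_u\|$. An edge $f$ of a star $S$ \emph{moves} to a vertex attaining this maximum if $\Delta(f)>32r\|S\|$.

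The set $G_u$ of edges that move to $u$ is a \emph{cluster} if $\|G_u\|\ge\|P_u\|/(16r)$. The set $S^\circ$ of edges of $S$ that do not move is a cluster if $\|S^\circ\|\ge\|S\|/4$.
\item Independently, with probability $a=1/(256r^2)$, each cluster picks a uniform cell of its segment and \emph{nominates} the edge stored there, if any. A nominee \emph{wins} if it meets no other nominee.
\item Evict from $\M$ every edge that meets a winner. Add each winner $f$ to $\M$. If its cluster is $G$, set $\ell(f)=\lfloor\log\|G\|\rfloor$ and $\D(f)=G\setminus\{f\}$.
\end{enumerate}
\end{framed}

Clusters are disjoint stars, so the edges of $\D(f)$ meet $f$. The winners are found in constant depth. Every nominee writes its identifier to its vertices, and marks a vertex as contested if it reads back a different one.

\subsubsection{Selecting the stars}

\paragraph{Rule A (arbitrary rank).}
In Step 4, each touched edge $f$ picks an edge $e\in X$ of largest level among those that meet $f$, and a vertex $v\in e\cap f$. Group the touched edges by the pair $(e,v)$. \emph{Save} a group $Z$ if $\|Z\|\ge1024\,r\,w(e)$. The stars of the next batch are the saved groups, without the edges matched in Step 5.

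These stars are large. Step 5 matches at most one edge of $Z$, so at least $|Z|/2\ge256\,r\,w(e)$ edges remain. Also, at the end of the batch every remaining $f\in Z$ has level at most $\ell(e)$. To see this, consider a matched edge that meets $f$. If it is old, its level is at most the old level of $f$, which is at most $\ell(e)$ because $f$ was touched. If it is a winner, it belongs to $X$. Otherwise its level is $0$.

\paragraph{Rule B (fixed rank).}
Call $B(v,j)$ \emph{heavy} if $\len(B(v,j))\ge\beta2^j$, where $\beta=4096r^2$. The \emph{load} $h(v)$ is the total length of the heavy buckets at $v$. We keep the vertices with $2^i\le h(v)<2^{i+1}$ in a bag $C_i$, and we keep a bit mask of the nonempty bags. These are updated at the end of each batch from the buckets that changed.

For a batch of $k$ updates, let $i^*$ be the largest $i$ with $\sum_{i'\ge i}\len(C_{i'})\ge4k$. If there is no such $i$, \emph{choose} all vertices of positive load. Otherwise, choose all vertices in the bags $C_i$ with $i>i^*$. Also choose the vertices in a uniformly random cyclic window of $\min\{4k,\len(C_{i^*})\}$ cells of $C_{i^*}$. At most $8k$ vertices are chosen. Let $H$ be their total load.

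Read the heavy buckets of the chosen vertices, and assign each edge found to one vertex at which it was found. Let $S_v$ be the set assigned to $v$. Select $S_v$ if $\|S_v\|\ge h(v)/(8r)$.

A selected star is large, because every $f\in S_v$ satisfies
\[
|S_v|\ge\frac{h(v)}{16r}\ge\frac{\beta\,2^{\ell(f)}}{16r}=256\,r\,2^{\ell(f)}.
\]
The buckets read contain at least $H/4$ entries, and hence at least $H/(4r)$ distinct edges. The sets not selected contain at most $H/(8r)$ edges. Therefore
\begin{equation}\label{eq:PH}
|P|\ge H/(8r).
\end{equation}

\section{Analysis of the algorithm}

\begin{theorem}\label{thm:main}
The algorithm always maintains a maximal matching, and it has the following guarantees.
\begin{enumerate}
\item For fixed $r$, with Rule B, a batch of $k$ updates has depth $O(\log k/\log\log k+\log\log N)$ with high probability. The expected total work for $t$ updates is $O(t)$. The constants depend on $r$.
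\item For arbitrary $r$, with Rule A, every batch has depth $O(\log N/\log\log N)$ with high probability. The expected total work for $t$ updates is $O(r^3t)$.
\end{enumerate}
\end{theorem}

Correctness was shown above. We bound the depth in Section~\ref{sec:depth} and the work in Section~\ref{sec:work}.

\subsection{Depth}\label{sec:depth}

Apart from Step 5, a batch uses a constant number of grouping, bag, allocation, and prefix minimum operations. Rule B also needs exact sums, to update the loads and the bit mask and to find $i^*$. Each of these sums has $O(\log N)$ terms, so a binary tree suffices. All of this has depth $O(\log\log N)$ with high probability.

Under Rule A, Step 5 applies Theorem~\ref{thm:static} to $F$, which proves the depth bound in part 2. Under Rule B we first shrink $F$, using a parallel form of the usual sunflower kernel (cf.~\cite{ER60}).

\begin{lemma}\label{lem:kernel}
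Let $r$ be fixed, and suppose that every matching in $F$ covers at most $b$ vertices, where $b\ge1$ is given. We can find $F'\subseteq F$ with $|F'|=O(b^r)$ such that every maximal matching of $F'$ is maximal in $F$. This takes $O(|F|)$ expected work and, with high probability, $O(\log\log N)$ depth.
\end{lemma}
\begin{proof}
Write edges as sorted $r$-tuples. Let $\kappa_r=1$ and $\kappa_j=1+2^{r+1}b\kappa_{j+1}$. For $j=r,\dots,0$, go through the sets of $j$ positions one after another. For each, group the remaining edges by their vertices in these positions, and truncate every segment to its first $2\kappa_j$ cells. A truncated group retains at least $\kappa_j$ edges. After round $j$, every set of $j$ vertices lies in at most $2^{r+1}\kappa_j$ remaining edges. In particular, the final set $F'$ has $O(b^r)$ edges.

Let $Y$ be a set of at most $b$ vertices that intersects every edge left after some truncation. We claim that $Y$ intersects the common $j$-set $T$ of each truncated group. This is clear for $j=r$. For $j<r$, if $Y\cap T=\emptyset$, then each retained edge of the group contains $T\cup\{y\}$ for some $y\in Y$. There are at most $2^{r+1}b\kappa_{j+1}<\kappa_j$ such edges, a contradiction.

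So $Y$ also intersects every edge removed by that truncation. Apply this to the truncations in reverse order, with $Y$ the set of vertices covered by a maximal matching of $F'$.
\end{proof}

Under Rule B there are at most $8k$ winners, since they are disjoint and each contains a chosen vertex. Each winner evicts at most $r$ edges. Hence
\begin{equation}\label{eq:X}
|X|\le k+8k(r+1)=O(k).
\end{equation}
Every edge of $F$ is new or meets an edge of $X$. So Lemma~\ref{lem:kernel} applies with $b=O(k)$, and gives $|F'|=k^{O(1)}$ for $k\ge2$ and $|F'|=O(1)$ for $k=1$.

Apply Theorem~\ref{thm:static} to $F'$ with the parameter $N'=\max\{r|F'|,\lceil\log N\rceil\}$, and allow it depth
\[
O(\log N'/\log\log N')=O(\log k/\log\log k+\log\log N).
\]
It fails to finish with probability at most $N'^{-3}$. In that case, run $O(\log N)$ copies of the algorithm of Lemma~\ref{lem:fast} below, with parameter $N'$ and the same depth allowance. Each copy uses $O(N'|F'|)$ work. With high probability in $N$ one of them finishes; if none does, we use the sequential greedy algorithm. This proves the depth bound in part 1. The expected work of Step 5 is $O(|U|)$.

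\subsection{Work}\label{sec:work}

\subsubsection{The settling step}

\begin{lemma}\label{lem:settle}
Condition on everything that happens before the nominations of a batch.
\begin{enumerate}
\item[(a)] The clusters contain at least $|P|/4$ edges.
\item[(b)] Each edge of a cluster $G$ wins with probability between $p_G/2$ and $p_G$, where $p_G=a/\|G\|$.
\item[(c)] The matched edges that meet any one edge of a cluster $G$ have total weight at most $|G|/32$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $x|P|$ edges move. If $G_u$ is not a cluster, then $|G_u|\le|P_u|/(8r)$. Such sets contain at most $|P|/8$ edges in total. If $S^\circ$ is not a cluster, then $|S^\circ|<|S|/2$, so it has fewer edges than moved out of $S$. Such sets contain at most $x|P|$ edges in total. The clusters therefore contain at least $\max\{x-1/8,\,1-2x\}\,|P|\ge|P|/4$ edges. This proves (a).

Let an edge $f$ of the star $S$ lie in the cluster $G$. Whether or not $f$ moved, the definitions give
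\[
\|G\|\ge\|S\|/4\qquad\text{and}\qquad\Delta(f)\le128\,r\,\|G\|.
\]
By Invariant~\ref{inv}, the matched edges that meet $f$ weigh at most $r2^{\ell(f)}\le|S|/256\le\|G\|/64\le|G|/32$. This proves (c).

The edge $f$ is nominated with probability $p_G\le1/(2r\Delta(f))$, which is at most $1/(2r|P_u|)$ for every $u\in f$. The same holds for the edges of the other clusters, and those clusters are independent of $G$. So, given that $f$ is nominated, the probability that another nominee contains a given $u\in f$ is at most $1/(2r)$. A union bound over $u\in f$ proves (b).
\end{proof}

\subsubsection{Epochs}

Following~\cite{BGS11}, an \emph{epoch} is a maximal period during which an edge stays in $\M$. Its weight is the weight of that edge. It is \emph{induced} if it ends by eviction. It is \emph{natural} if it ends by deletion or lasts until the end of the sequence. Let $A$ be the sum of the cluster sizes $|G|$ over all winners of all batches.

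\begin{lemma}\label{lem:epochs}
We have $\E[A]=O(t)$, and the expected total weight of all epochs is $O(t)$. Moreover, $\E\big[\sum|P|\big]=O(r^2t)$, where the sum is over all batches.
\end{lemma}
\begin{proof}
Order the edges by deletion time, with the edges that are never deleted last and ties broken by identifier. This order is fixed in advance. The \emph{credit} of a winner $f$ with cluster $G$ is the number of edges of $G$ that come no later than $f$. Let $C$ be the total credit of all winners, and let $\mu=\sum p_G|G|^2$, summed over all clusters of all batches. By Lemma~\ref{lem:settle}(b), a cluster contributes at most $p_G|G|^2$ to $A$ in conditional expectation. It contributes at least $(p_G/2)(1+\dots+|G|)$ to $C$. Hence
\[
\E[A]\le\E[\mu]\qquad\text{and}\qquad\E[C]\ge\E[\mu]/4.
\]

Suppose that the epoch of a winner $f$ is natural. Every edge counted in its credit then stays in $\D(f)\cup\{f\}$ until it is deleted or the sequence ends. So it never joins another cluster, and the total credit of natural epochs is at most $t$.

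By Lemma~\ref{lem:settle}(c), the induced epochs have total weight at most $A/32$. The credit of a winner is less than twice its weight. Therefore $C\le t+A/16$. Taking expectations gives $\E[\mu]/4\le t+\E[\mu]/16$, and so $\E[A]\le\E[\mu]\le6t$.

The epochs of winners have total weight at most $2A$. Every other epoch has weight $1$. At most $t$ of these are natural, and at most $A/32$ are induced. Finally, $p_G|G|^2\ge a|G|/2$, so Lemma~\ref{lem:settle}(a) gives $\mu\ge(a/8)\sum|P|$.
\end{proof}

\subsubsection{Bounding the total work}

Write $w(X)=\sum_{e\in X}w(e)$. Each epoch contributes to $X$ in at most two batches, so $\E\big[\sum w(X)\big]=O(t)$.

\begin{lemma}\label{lem:touch}
Summed over all batches, the expected number of touched edges is $O(r^2t)$ under Rule A. It is $O(t)$ under Rule B for fixed $r$.
\end{lemma}
\begin{proof}
Under Rule A, the groups that are not saved contain at most $1024r^2w(X)$ edges. The saved groups contain at most twice as many edges as the set $P$ of the next batch, or at most $t$ edges if this is the last batch. Now apply Lemma~\ref{lem:epochs}.

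Under Rule B, condition on the state at the start of a batch. All bucket lengths and loads below refer to this state. No edge enters a bucket before Step 6. For $v\in e\in X$, the buckets $B(v,j)$ with $j\le\ell(e)$ that are not heavy contain at most $2\beta w(e)$ edges. The heavy ones contain at most $h(v)$ edges. Let $V(X)$ be the set of vertices of the edges in $X$. The number of touched edges is then at most
\[
2\beta r\,w(X)+\sum_{v\in V(X)}h(v).
\]
The chosen vertices contribute at most $H$ to the sum. If $i^*$ does not exist, the other vertices contribute nothing. Otherwise each of them contributes less than $2^{i^*+1}$, and by~\eqref{eq:X} there are $O(k)$ of them.

At least $k$ vertices are chosen in expectation. If the window is all of $C_{i^*}$, this holds because the chosen bags have total length at least $4k$. If not, it holds because each of the at least $\len(C_{i^*})/4$ vertices of $C_{i^*}$ is chosen with probability $4k/\len(C_{i^*})$. Thus $\E[H]\ge k2^{i^*}$, and the sum has expectation $O(\E[H])$. By~\eqref{eq:PH}, this is $O(\E|P|)$. Sum over the batches and apply Lemma~\ref{lem:epochs}.
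\end{proof}

We can now finish the proof of Theorem~\ref{thm:main}. The edges of $U$ that are not touched edges are insertions, evicted edges, or members of released sets $\D(e)$. By Lemma~\ref{lem:epochs}, their expected total number is $O(t)$. Hence $\E\big[\sum|U|\big]=O(r^2t)$ under Rule A, and $\E\big[\sum|U|\big]=O(t)$ under Rule B.

Outside Step 5, we spend $O(r)$ expected amortized work on each update and on each edge of $P$ or $U$. For each $e\in X$, we spend a further $O(r\,w(e))$ to inspect its $r(\ell(e)+1)$ bucket headers and the array $\D(e)$.

Rule B has two further costs. Updating the loads and the bags $C_i$ takes constant amortized work per changed bucket. Selecting the stars takes $O(k+H+i_{\max})$ work, where $C_{i_{\max}}$ is the highest nonempty bag. Here we use that the heavy buckets of $v$ have level at most $\log h(v)$. Since $2^{i_{\max}}\le\E[H]$, the selection costs $O(k+\E|P|)$ in expectation.

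Under Rule A, Step 5 costs $O(r)$ per edge of $U$ and $O(r^3)$ per epoch that it starts, in expectation. Under Rule B it costs $O(|U|)$. By Lemmas~\ref{lem:epochs} and~\ref{lem:touch}, the totals are $O(r^3t)$ and $O(t)$, respectively. \qed

\subsection{A lower bound on the depth}

Beame and H{\aa}stad~\cite{BH89} proved that a CRCW PRAM with polynomially many processors needs $\Omega(\log n/\log\log n)$ steps to compute the parity of $n$ bits. This holds even with nonuniform programs and unlimited memory. A standard reduction transfers their bound to our problem.

\begin{theorem}\label{thm:lower}
Suppose that an algorithm processes a batch of $k$ insertions into the empty graph with $k^{O(1)}$ expected work. If it produces a maximal matching within depth $D$ with probability at least $2/3$, then $D=\Omega(\log k/\log\log k)$.
\end{theorem}
\begin{proof}
Let $n=\lfloor\sqrt k\rfloor$, and let $x_1,\dots,x_n$ be bits. For each $i<j$, insert $\{i,j\}$ if $x_i=x_j=1$, and otherwise insert an edge on two private vertices. Pad the batch to size $k$ with more private edges. The vertices $i$ with $x_i=1$ form a clique. A maximal matching leaves one of them unmatched if and only if their number is odd. So the parity can be read off in constant depth.

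Abort a run that exceeds depth $D$ or six times the bound on the expected work. It still succeeds with probability at least $1/2$, and success can be checked in constant depth. Run $n+1$ copies in parallel. By a union bound, some fixed choice of the random bits makes at least one copy succeed on each of the $2^n$ inputs. This computes parity deterministically in depth $O(D)$ with polynomially many processors.
\end{proof}

\section{The static subroutine}\label{sec:static}

We now prove Theorem~\ref{thm:static}. We may assume that $N$ exceeds a large constant. A concurrent write renames the vertices to $\{1,\dots,rm\}$. Let $\Lambda=2^{\lceil\sqrt{\log N}\rceil}$. We first allow a factor $\Lambda$ of extra work, and then remove it.

\begin{lemma}\label{lem:fast}
A maximal matching can be computed with $O(\Lambda rm)$ work and, with high probability, depth $O(\log N/\log\log N)$.
\end{lemma}

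The algorithm uses adaptive sampling rates in the spirit of Ghaffari~\cite{Gha16}. It gathers the neighborhoods of a sampled graph for many phases at once, as Ghaffari and Uitto~\cite{GU19} do. Each phase then takes constant depth by exhaustive search.

\subsection{The process}

We compute a maximal independent set of the line graph. Its \emph{nodes} are the edges of the hypergraph, and two nodes are adjacent if they meet. When a node joins the output, it and its neighbors die. Let $\Gamma(f)$ be the set of living nodes equal or adjacent to $f$, and let $d(f)=|\Gamma(f)|$. Given any set of marked nodes, each $f$ can find a marked node of $\Gamma(f)$, or learn that there is none, in constant depth with $rm$ processors. To do so, the marked nodes write to their vertices, and all nodes read theirs.

Let $K$ be the largest power of two with $K^{100}\le\log N$, and let $Q=K^{12}$. Each living node has a \emph{height} $j(f)\ge3$, initially $\lceil\log_KN\rceil$. With high probability we will always have
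\begin{equation}\label{eq:height}
d(f)\le K^{j(f)}.
\end{equation}

\paragraph{Certificates.}
Let $I$ be the greedy maximal independent set of a graph with ordered nodes. Call a set $J$ a \emph{certificate} if, for every $z\in J$, each earlier neighbor $y$ of $z$ has a neighbor in $J$ that is earlier than $y$.

Every certificate is contained in $I$. Otherwise, let $z$ be the earliest node of $J\setminus I$. It has an earlier neighbor $y\in I$, and $y$ has a still earlier neighbor in $J$. That neighbor belongs to $I$, a contradiction.

Membership of $x$ in $I$ can be decided by recursing on the earlier neighbors of $x$ in increasing order, and stopping at the first positive answer. If $x\in I$, the nodes that receive a positive answer form a certificate containing $x$. Yoshida, Yamamoto, and Ito~\cite{YYI09} bounded the cost of this recursion under a uniformly random order. Summed over all starting nodes, the expected number of calls is at most the number of nodes plus the number of edges of the graph.

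\begin{framed}
\noindent\textbf{One phase.}
\begin{enumerate}
\item For $\rho=0,\dots,11$ in turn, do the following for all heights $j\equiv\rho\pmod{12}$ in parallel.

Sample each living node of height $j$ with probability $p_j=\min\{1,K^{4-j}\}$. Order the sample $Z_j$ at random, and let $I_j$ be the greedy maximal independent set of the graph that it induces. \emph{Accept} $x\in I_j$ if it belongs to a certificate of size at most $Q$ in this graph, and has no neighbor in a sample $Z_{j'}$ of this step with $j'>j$. The accepted nodes join the output.
\item For each $j\ge4$, run $\Theta(\log N)$ series of $K$ trials. A trial marks every living node independently with probability $K^{2-j}$, and \emph{hits} $f$ if $\Gamma(f)$ contains a marked node. A living node of height $j$ keeps its height if all trials of some series hit it. Otherwise its height decreases by one.
\end{enumerate}
\end{framed}

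The accepted nodes are independent. If $d(f)>K^{j-1}$, then all trials of a given series hit $f$ with probability at least $1-Ke^{-K}\ge1/2$. So the height of $f$ stays $j$ with high probability, and~\eqref{eq:height} is preserved. Let $\Psi=\sum K^{j(f)}$, summed over the living nodes.

\begin{lemma}\label{lem:phase}
If~\eqref{eq:height} holds at the start of a phase, then the value $\Psi'$ at its end satisfies $\E[\Psi']\le34\Psi/K$.
\end{lemma}
\begin{proof}
We first count the pairs $(f,g)$ with $g\in\Gamma(f)$ and $j(f)\le j(g)$ that survive all twelve steps. Fix $j$, and condition on the state at the start of the step that handles height $j$. Let $V_j$ be the set of living nodes of height $j$. Let $n_j$ be the number of nodes of height \emph{at least} $j$ that were alive at the start of the phase.

For each living $g$ of height at least $j$, split $\Gamma(g)\cap V_j$ into as few \emph{blocks} of size at most $K^j$ as possible. By~\eqref{eq:height}, there are at most $n_j+|V_j|\le2n_j$ blocks in total. For a block $T$, let $Y_T=0$ if $T\cap I_j\ne\emptyset$. Otherwise, let $Y_T$ be the number of nodes of $T$ that have no neighbor in $I_j$.

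We can generate $I_j$ by scanning $V_j$ in random order, and tossing the sampling coin of a node only if it has no neighbor in the set built so far. Then $Y_T$ is at most the number of failed tosses in $T$ before the first successful one. Hence $\E[Y_T]\le1/p_j-1\le K^{j-4}$.

Let $R$ be the set of nodes of $I_j$ that are not accepted. The graph induced by $Z_j$ has at most $2n_jK^{8-j}$ nodes and edges in expectation. By~\cite{YYI09}, the expected number of nodes of $I_j$ that lie in no certificate of size at most $Q$ is at most $2n_jK^{8-j}/Q=2n_jK^{-4-j}$. A node of $Z_j$ has a sampled neighbor of greater height with probability at most $K^j\cdot K^{4-(j+12)}=K^{-8}$, and $\E|Z_j|\le n_jK^{4-j}$. Therefore $\E|R|\le3n_jK^{-4-j}$.

Suppose that $(f,g)$ survives and $j(f)=j$. Let $T$ be the block of $g$ that contains $f$. Then $T$ contains a node of $R$, or $f$ is adjacent to a node of $R$, or $f$ is counted by $Y_T$. By~\eqref{eq:height}, each node of $R$ accounts for at most $K^{2j}$ pairs of each of the first two kinds. So the expected number of these surviving pairs is at most
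\[
2n_jK^{j-4}+2K^{2j}\cdot3n_jK^{-4-j}=8n_jK^{j-4}.
\]
Since $\sum_jn_jK^j\le2\Psi$, the degrees of the surviving nodes satisfy $\E\big[\sum_fd(f)\big]\le32\Psi/K^4$.

Now consider a surviving node $f$ of height $j$. If $d(f)\ge K^{j-3}$, it contributes at most $K^3d(f)$ to $\Psi'$. Otherwise $j\ge4$, and each trial hits it with probability at most $1/K$. It then keeps its height with probability $O(K^{-K}\log N)\le1/K$, so it contributes at most $2K^{j-1}$ in expectation. Altogether, $\E[\Psi']\le32\Psi/K+2\Psi/K$.
\end{proof}

Initially $\Psi\le KN^2$. So, with high probability, no node is alive after $O(\log N/\log K)=O(\log N/\log\log N)$ phases.

\subsection{Constant depth per phase}

Everything in a phase takes constant depth with $rm\log^{O(1)}N$ processors, except the search for certificates. We prepare this search for a \emph{stage} of $Q$ consecutive phases at once.

At the start of a stage, every node tosses its sampling coin for each phase $i$ of the stage and each height $j$. Let $L_{i,j}$ be the set of living nodes of current height at most $j+Q$ whose coin for $(i,j)$ succeeds. A height drops by at most one per phase, so $L_{i,j}$ will contain the sample $Z_j$ of phase $i$. By~\eqref{eq:height}, each $f\in L_{i,j}$ has at most $K^{Q+4}$ neighbors in $L_{i,j}$ in expectation. By a Chernoff bound, $|\Gamma(f)\cap L_{i,j}|\le K^{2Q}$ with high probability. We do the following for all $(i,j)$ in parallel.

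First we build neighbor tables. In each of $\Theta(\log N)$ parallel repetitions, every node of $L_{i,j}$ picks one of $2K^{2Q}$ colors at random. For each repetition and color, $f$ records a node of $\Gamma(f)\cap L_{i,j}$ with that color, or itself if there is none. A given member of this set is the only one with its color with probability at least $1/2$. So, with high probability, the table of $f$ lists the whole set. The table has $\tau\le K^{3Q}$ cells.

Next, for each node $x$ and each sequence of $2Q$ table positions, one processor follows that sequence from $x$ and records where it ends. This takes depth $O(Q)$. It yields an array of $\tau^{2Q}$ cells that lists all nodes within distance $2Q$ of $x$ in the graph induced by $L_{i,j}$.

If $x$ lies in a certificate of size at most $Q$, then it lies in one within this distance. Indeed, start from $x$ and add only the nodes that the definition requires; each is within distance two of a node added before. During phase $i$, we therefore try all $Q$-tuples of cells of the array of $x$. For each tuple we test whether its nodes include $x$, lie in $Z_j$, and form a certificate. Given the tables, this test is an AND--OR formula of constant depth and size $O(Q^2\tau^2)$.

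A stage thus has depth $O(Q)$. It uses
\[
rm\cdot\tau^{O(Q^2)}\log^{O(1)}N=rm\cdot2^{O(K^{36}\log K)}=rm\cdot2^{o(\sqrt{\log N})}
\]
processors. Unless one of the high-probability events above fails, it reproduces the process exactly. At the end we check the output in constant depth, and run the sequential greedy algorithm if the check fails. This proves Lemma~\ref{lem:fast}. \qed

\subsection{Reducing the work}

We use a variant of the filtering argument of Lattanzi et al.~\cite{LMSV11}.

\begin{lemma}\label{lem:filter}
Sample each of at most $m$ edges independently with probability $p$. Let $M$ be any maximal matching of the sample, and let $y(M)$ be the number of edges that meet no edge of $M$. For every $\theta\ge1$,
\[
p\,\E[y(M)]\le\E|M|\,\ln\theta+m/\theta.
\]
\end{lemma}
\begin{proof}
A fixed matching $M'$ can be the outcome only if none of the $y(M')$ edges that avoid it is sampled. This has probability at most $e^{-p\,y(M')}$. Hence
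\[
\E\big[e^{p\,y(M)}\theta^{-|M|}\big]\le\sum_{M'}\theta^{-|M'|}\le(1+1/\theta)^m\le e^{m/\theta}.
\]
Jensen's inequality gives the claim.
\end{proof}

\begin{lemma}\label{lem:base}
A maximal matching can be computed with $O(r^2m)$ expected work and, with high probability, depth $O(\log N/\log\log N)$.
\end{lemma}
\begin{proof}
If $r\ge\Lambda$, apply Lemma~\ref{lem:fast}. So assume $r<\Lambda$. Group the incidences by vertex, and call a vertex \emph{high} if its segment has length at least $\Lambda^4$. There are at most $z=2rm/\Lambda^4$ high vertices.

Suppose that there is a high vertex, so that $z\ge1$. Sample the edges that contain a high vertex with probability $1/\Lambda$, and apply Lemma~\ref{lem:fast} to the sample. The resulting matching has at most $z$ edges. By Lemma~\ref{lem:filter} with $\theta=N$, at most $\Lambda(z\ln N+1)\le m/\Lambda$ edges with a high vertex remain free in expectation. Apply Lemma~\ref{lem:fast} to these too. Both calls take $O(rm)$ expected work.

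Every edge that is still free now meets at most $r\Lambda^4\le\Lambda^5$ free edges. Run $6\log\Lambda+1$ rounds of Luby's algorithm~\cite{Luby86} on them, stopping early if none remains. In each round, the free edges draw random priorities, and those that precede all their free neighbors are matched. We keep the incidences of the free edges ordered by vertex and compact them after each round. By prefix and suffix minima, a round then has depth $O(\log\log N)$ and work linear in the remaining size. The total depth is $O(\sqrt{\log N}\log\log N)$.

A free edge $f$ is matched with probability $1/d(f)$, and it then removes $d(f)$ edges. An edge meets at most $r$ newly matched edges. So each round removes at least a $1/r$ fraction of the free edges in expectation, and all rounds together take $O(r^2m)$ expected work.

Each round also removes at least half of the pairs of free edges that meet, in expectation~\cite{MRSZ11}. After $6\log\Lambda$ rounds, at most $m/\Lambda$ such pairs remain in expectation. The last round removes all isolated edges, and leaves at most $2m/\Lambda$ edges in expectation. Finish with Lemma~\ref{lem:fast}.
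\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
Apply Lemma~\ref{lem:base} three times. Each call receives a sample of the edges that are still free. The sampling probabilities are $1/r$, then $1/\lceil\sqrt r\rceil$, and finally $1$. The union of the three matchings is maximal.

Let $\phi=2\nu\ln r+m/r^2$. By Lemma~\ref{lem:filter} with $\theta=r^2$, at most $r\phi$ edges remain free in expectation after the first call, and $O(\sqrt r\,\phi)$ after the second. The three inputs therefore have expected total size $m/r+O(\sqrt r\,\phi)=O(m/r+r\nu)$. The expected work is $O(rm+r^3\nu)$.
\end{proof}

\section{Conclusion and open problems}

One round of settling and one static computation per batch suffice to maintain a maximal matching with constant amortized work. Settling the heaviest stars first makes the depth depend on the batch size. Three gaps remain.
\begin{itemize}
\item[(1)] For very small batches, the additive $O(\log\log N)$ term dominates, and we have no matching lower bound. Can it be removed without increasing the work?
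\item[(2)] For unbounded rank, our work is $O(r^3)$ per update, while an update has size only $r$. Is $O(r)$ work possible at optimal depth?
\item[(3)] Our work bounds are amortized, hold in expectation, and assume an oblivious adversary. Can the same depth be attained with worst-case work bounds, or against an adaptive adversary?
\end{itemize}

\end{document}
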